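\documentclass[a4paper,11pt]{article}
\usepackage[small]{titlesec}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,top=3.5cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\di}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Even log-concave measures satisfy the exponential S-inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $1-\mu(tK)\le(1-\mu(K))^t$ for every even log-concave probability measure $\mu$, every origin-symmetric convex set $K$ and every $t\ge1$. This is the optimal form of Borell's lemma under symmetry, and it improves the exponent $(t+1)/2$ of Lov\'asz--Simonovits and Gu\'edon. It establishes the S-inequality for the product exponential measure, previously known for unconditional sets, and gives the best constants in the Kahane--Khinchine inequalities for symmetric log-concave vectors. We also obtain sharp versions for $s$-concave measures, for non-symmetric sets, and for Minkowski sums. The last one extends the Gaussian S-inequality to two sets.
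\end{abstract}

\section{Introduction}

Let $s\in\R$. A probability measure $\mu$ on $\R^n$ is called $s$-concave if
\begin{equation}\label{eq:s_concave}
\mu((1-\lambda)A+\lambda B)\ge\big((1-\lambda)\mu(A)^s+\lambda\mu(B)^s\big)^{1/s}
\end{equation}
for all compact sets $A,B$ of positive measure and all $\lambda\in[0,1]$. For $s=0$ the right-hand side is read as $\mu(A)^{1-\lambda}\mu(B)^\lambda$, and $\mu$ is called log-concave. A basic question about these measures is how fast $\mu(tK)$ must grow with $t$ when $K$ is an origin-symmetric convex set.

Borell's lemma \cite{Borell74} shows that, for log-concave $\mu$, the complement of $tK$ has exponentially small measure. Using localization, Lov\'asz and Simonovits \cite{LS} for Euclidean balls, and Gu\'edon \cite{Guedon} for all origin-symmetric convex sets, brought this estimate to the form
\begin{equation}\label{eq:LSG}
1-\mu(tK)\le(1-\mu(K))^{\frac{t+1}{2}},\qquad t\ge1.
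\end{equation}
Gu\'edon also treated $s>0$. Extensions to Borel sets and to negative $s$ are due to Nazarov, Sodin, and Volberg \cite{NSV}, Bobkov and Nazarov \cite{BN}, and Fradelizi \cite{Fradelizi}. Equality holds in \eqref{eq:LSG} for $K=[-1,1]$ and an exponential distribution on $[-1,\infty)$, which is far from being even.

For an even log-concave measure on the line, the log-concavity of the tails gives the stronger bound
\begin{equation}\label{eq:S}\tag{S}
1-\mu(tK)\le(1-\mu(K))^{t},\qquad t\ge1.
\end{equation}
The problem we consider is whether \eqref{eq:S} holds for even log-concave measures in every dimension. The usual localization does not reduce it to the line, because the needles of an even measure need not be even.

Sharp results for even measures have so far been obtained for particular measures. One says that $\mu$ satisfies the S-inequality if, among origin-symmetric convex sets of given measure, the strip $\{|x_1|\le r\}$ minimizes $\mu(tK)$ for every $t\ge1$. For the Gaussian measure this was asked by Shepp, and proved by Kwapie\'n and Sawa \cite{KS} for unconditional sets and by Lata{\l}a and Oleszkiewicz \cite{LO} in general. For the product exponential measure $2^{-n}e^{-\|x\|_1}\di x$, the S-inequality is exactly \eqref{eq:S}. Nayar and Tkocz \cite{NT1,NT2} proved it for unconditional sets by induction on the dimension. As far as we know, the case of general origin-symmetric convex sets has remained open even for this measure. See Tsuji \cite{Tsuji} for functional forms of such dilation inequalities.

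In this note we prove \eqref{eq:S} in full generality. Our starting point is an idea of Armeniakos and Ulivelli \cite{AU1,AU2}. To study dilates of $K$, they take a different perturbation of $K$, determined by an equation attached to the pair $(\mu,K)$, and compare it with the support function of $K$. In \cite{AU2} this links the dimensional Brunn--Minkowski inequality to the (B)-conjecture, that is, to the log-concavity of $t\mapsto\mu(e^tK)$. We follow the same plan with a nonlinear version of their equation, posed on polytopes. The (B)-property itself, whose proof was recently announced in \cite{OpenAI}, is not used.

We first fix some notation. All measures are probability measures with a density on $\R^n$, so that $s\le1/n$ in \eqref{eq:s_concave}. Convex sets are closed and non-empty, and $h_K(x)=\sup_{y\in K}\langle x,y\rangle$. For $r\ge0$ we set
\[
F_s(r)=1-(1-sr)_+^{1/s}\quad(s\ne0),\qquad F_0(r)=1-e^{-r}.
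\]
Each $F_s$ is a concave distribution function on $[0,\infty)$, strictly increasing as long as it is smaller than $1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu$ be an even $s$-concave measure on $\R^n$, and let $K$ be an origin-symmetric convex set with $\mu(K)=F_s(r)\in(0,1)$. Then
\[
\mu(tK)\ge F_s(tr)\quad\text{for }t\ge1,\qquad\qquad \mu(tK)\le F_s(tr)\quad\text{for }0<t\le1.
\]
In particular, every even log-concave measure satisfies \eqref{eq:S}, and the product exponential measure satisfies the S-inequality.
\end{theorem}\noindent
The bounds are attained for all $n$, $s$, $r$ and $t$. Indeed, the measure with density proportional to $(1-s\|x\|_1)^{1/s-n}$ on $\{s\|x\|_1<1\}$, or to $e^{-\|x\|_1}$ if $s=0$, is $s$-concave by \cite{Borell75}, and it gives mass $F_s(r)$ to the strip $\{|x_1|\le r\}$. Hence all these measures satisfy the S-inequality. For $s=1/n$ this is the uniform measure on a cross-polytope.

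For a positive random variable $Z$, write $M_p(Z)=(\E Z^p)^{1/p}$ and $M_0(Z)=\exp\E\log Z$. Let $\xi_s$ have distribution function $F_s$.

\begin{corollary}\label{cor:moments}
Let $X$ have an even $s$-concave distribution on $\R^n$, and let $\|\cdot\|$ be a non-zero seminorm. Let $-1<q<p$, with $p<-1/s$ if $s<0$. Then
\[
\frac{M_p(\|X\|)}{M_q(\|X\|)}\le\frac{M_p(\xi_s)}{M_q(\xi_s)}.
\]
In particular, if $X$ is log-concave and $p,q\neq0$, then
\[
(\E\|X\|^p)^{1/p}\le\frac{\Gamma(p+1)^{1/p}}{\Gamma(q+1)^{1/q}}\,(\E\|X\|^q)^{1/q}.
\]
\end{corollary}\noindent
The constants are optimal, by the examples above. For $\|x\|=|\langle x,v\rangle|$ these are classical inequalities of Berwald type; see \cite{MP}. For general norms, comparisons with larger constants follow from \cite{Borell74,Latala,Guedon}.

\medskip

Our second result shows that the loss in \eqref{eq:LSG} comes only from the choice of the centre of dilation. It requires no symmetry of either the measure or the set.

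\begin{theorem}\label{thm:centre}
Let $\mu$ be an $s$-concave measure on $\R^n$, and let $K$ be a compact convex set with $\mu(K)=F_s(r)\in(0,1)$. There is a point $z\in K$ such that the sets $K_t=z+t(K-z)$ satisfy
\[
\mu(K_t)\ge F_s(tr)\quad\text{for }t\ge1,\qquad\qquad \mu(K_t)\le F_s(tr)\quad\text{for }0<t\le1.
\]
\end{theorem}\noindent
Applying this to the translates of $K$, we see that the concentration function $Q(K)=\sup_y\mu(K+y)$ of any log-concave measure satisfies $1-Q(tK)\le(1-Q(K))^t$ for $t\ge1$. Maximizing over translates similarly replaces symmetry in the Gaussian (B)-theorem of Paouris and Pathak \cite{PP}.

\medskip

The last result concerns Minkowski sums. We denote by $\gamma_n$ the standard Gaussian measure and put $\Psi(r)=\gamma_1([-r,r])$.

\begin{theorem}\label{thm:sum}
Suppose either that $\mu$ is even and $s$-concave and $F=F_s$, or that $\mu=\gamma_n$ and $F=\Psi$. Let $A,B$ be origin-symmetric convex sets with $\mu(A)=F(\alpha)<1$ and $\mu(B)=F(\beta)<1$. Then
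\[
\mu(\lambda A+\kappa B)\ge F(\lambda\alpha+\kappa\beta)\qquad\text{for all }\lambda,\kappa\ge1.
\]
In particular, for every even log-concave measure $\mu$,
\[
1-\mu(A+B)\le(1-\mu(A))(1-\mu(B)),
\]
while for the Gaussian measure
\begin{equation}\label{eq:gauss_sum}
\Psi^{-1}(\gamma_n(A+B))\ge\Psi^{-1}(\gamma_n(A))+\Psi^{-1}(\gamma_n(B)).
\end{equation}
\end{theorem}\noindent
Parallel strips give equality for $\gamma_n$, and parallel coordinate strips give equality for the measures described after Theorem \ref{thm:main}. Inequality \eqref{eq:gauss_sum} is the symmetric counterpart of an inequality of Borell \cite{Borell08}, in which $\Psi$ is replaced by the Gaussian distribution function and half-spaces are extremal. The choice $B=\{0\}$ gives the theorem of Lata{\l}a and Oleszkiewicz, which our proof does not use.

\medskip

All three theorems come from the solvability of one system of equations, \eqref{eq:balance} below. The logical structure of the note is
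\[
\text{solution of \eqref{eq:balance}}\ \Longrightarrow\
\begin{cases}
\ \text{dilates (Theorems \ref{thm:main} and \ref{thm:centre})}\ \Longrightarrow\ \text{moments (Corollary \ref{cor:moments})},\\[3pt]
\ \text{Minkowski sums (Theorem \ref{thm:sum})}.
\end{cases}
\]

\section{Preliminaries and proofs}

We begin by explaining how our equation arises from the one in \cite{AU1,AU2}. This paragraph is motivation, and the proofs do not depend on it. Let $\di\mu=e^{-u}\di x$, and let $K$ be smooth, with Gauss map $\nu_K$ and positive definite second fundamental form ${\rm II}$. If $h_K$ is perturbed in the direction $\rho:\partial K\to\R$, each boundary point moves along a line with velocity $y=\rho\,\nu_K+{\rm II}^{-1}\nabla_{\partial K}\rho$. The elliptic equation of Armeniakos and Ulivelli can be rewritten as
\begin{equation}\label{eq:AU}
\operatorname{div}_{\partial K}y-\langle\nabla u,y\rangle=\frac1{\mu(K)}\int_{\partial K}\rho\di\mu-1,
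\end{equation}
and their strong dimensional Brunn--Minkowski condition says that its solution is at most $h_K(\nu_K)$ on average. When $\rho>0$, the left-hand side of \eqref{eq:AU} is the logarithmic derivative, at $\partial K$, of the density that $\mu$ induces on the line. Thus \eqref{eq:AU} asks that all the lines look alike at the boundary. We shall ask instead that $\partial K$ divide the mass of all the lines in the same proportion. This condition is invariant under scaling of $\rho$, and a suitably normalized solution will lie below the support function pointwise.

For polytopes, the lines are replaced by one convex cell per facet. Let $\nu_1,\dots,\nu_N$ be distinct unit vectors, let $h_1,\dots,h_N\in\R$, and put $\ell_i(x)=\langle x,\nu_i\rangle-h_i$. For $\rho\in(0,\infty)^N$ define
\[
G_\rho(x)=\max_{1\le i\le N}\frac{\ell_i(x)}{\rho_i},\qquad C_i(\rho)=\Big\{x\in\R^n:\ G_\rho(x)=\frac{\ell_i(x)}{\rho_i}\Big\}.
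\]
The set $\{G_\rho\le\tau\}$ is the polyhedron obtained by replacing each $h_i$ with $h_i+\tau\rho_i$. The cells $C_i(\rho)$ are convex polyhedra, possibly empty, which cover $\R^n$. For $i\ne j$ the affine function $\ell_i/\rho_i-\ell_j/\rho_j$ is not constant, so two cells meet in a Lebesgue null set. We call the family $(\ell_i)$ symmetric if for every $i$ there is $i'$ with $\nu_{i'}=-\nu_i$ and $h_{i'}=h_i$.

Partitions into convex pieces that all inherit a given ratio are the basis of localization \cite{GM,LS}, and Klartag \cite{Klartag} obtains such pieces from a single guiding function. Cells generated by moving the facets at different speeds are known in computational geometry as weighted skeletons; see Aurenhammer \cite{Aurenhammer}, who prescribes their masses inside the polytope. The following statement combines these two features.

\begin{theorem}\label{thm:balance}
Let $\mu$ be a probability measure with a density, and let $D=\bigcap_i\{\ell_i\le0\}$. Assume that $a=\mu(D)>0$ and that $\mu(\{\ell_i>0\})>0$ for every $i$. Then there exists $\rho\in(0,\infty)^N$ such that
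\begin{equation}\label{eq:balance}
\mu(C_i(\rho)\cap D)=a\,\mu(C_i(\rho)),\qquad i=1,\dots,N.
\end{equation}
If $\mu$ is even and $(\ell_i)$ is symmetric, one can take $\rho_{i'}=\rho_i$ for every $i$.
\end{theorem}

\begin{proof}
For $\theta\in\R^N$ write $\rho_i=e^{\theta_i}$ and
\[
E_i(\theta)=\mu(C_i(\rho)\cap D)-a\,\mu(C_i(\rho)).
\]
Then $|E_i|\le1$ and $\sum_iE_i=0$. For fixed $\theta$, the maximum defining $G_\rho(x)$ is attained at a unique index for almost every $x$. Hence $E=(E_1,\dots,E_N)$ is continuous, by dominated convergence.

For every integer $m\ge1$, Brouwer's theorem gives a fixed point $\theta^m$ of the map $-mE$ on $[-m,m]^N$. Thus
\begin{equation}\label{eq:fixed}
E(\theta^m)=-\frac{\theta^m}{m},\qquad\sum_{i=1}^N\theta_i^m=0.
\end{equation}
In the symmetric case, if $\theta_{i'}=\theta_i$ for all $i$, then $C_{i'}(\rho)=-C_i(\rho)$ and $E_{i'}(\theta)=E_i(\theta)$. We may then choose the fixed points in this subspace. It suffices to prove that $(\theta^m)$ is bounded, since by \eqref{eq:fixed} every accumulation point is a zero of $E$.

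Suppose that it is unbounded. Passing to a subsequence and relabelling, we may assume that $\theta^m_1\ge\dots\ge\theta^m_N$. As the coordinates add up to zero, we may also assume that $\theta^m_k-\theta^m_{k+1}\to\infty$ for some fixed $k<N$. The sum of the $k$ largest coordinates is non-negative. Therefore, if $U_m$ is the union of the first $k$ cells associated with $\theta^m$, then \eqref{eq:fixed} gives
\begin{equation}\label{eq:sign}
\mu(U_m\cap D)-a\,\mu(U_m)=\sum_{i\le k}E_i(\theta^m)\le0.
\end{equation}
Along the subsequence, $\rho_i/\rho_j\to\infty$ whenever $i\le k<j$. If $\ell_i(x)<0$ for all $i$, then eventually $\ell_1(x)/\rho_1>\ell_j(x)/\rho_j$ for all $j>k$, so that $x\in U_m$. If $\ell_N(x)>0$, then eventually $\ell_N(x)/\rho_N>\ell_i(x)/\rho_i$ for all $i\le k$, so that $x\notin U_m$. By Fatou's lemma,
\[
\lim_m\mu(U_m\cap D)=a,\qquad\limsup_m\mu(U_m)\le1-\mu(\{\ell_N>0\})<1.
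\]
Since $a>0$, this contradicts \eqref{eq:sign}.
\end{proof}

We shall apply Theorem \ref{thm:balance} as follows. Let $P$ be a polytope with $a=\mu(P)\in(0,1)$. Each facet, with outer unit normal $\nu$, defines an affine function $\ell(x)=\langle x,\nu\rangle-h_P(\nu)$. We discard those for which $\mu(\{\ell>0\})=0$, and denote the remaining ones by $\ell_1,\dots,\ell_N$. Here $N\ge1$, because $a<1$. The discarded functions are non-positive on the support $\Omega$ of $\mu$, so $P\cap\Omega=D\cap\Omega$. Let $\rho$ solve \eqref{eq:balance}, and write $G=G_\rho$, $C_i=C_i(\rho)$ and $m_i=\mu(C_i)$. Since $D=\{G\le0\}$ and $G=\ell_i/\rho_i$ on $C_i$, we have
\begin{equation}\label{eq:cells}
\sum_im_i=1,\qquad\mu(C_i\cap\{\ell_i\le0\})=a\,m_i.
\end{equation}
If $\mu$ is even and $P=-P$, the remaining family is symmetric and we take $\rho_{i'}=\rho_i$. Then $G$ is even, and the inequality $\ell_i\ge\ell_{i'}$ on $C_i$ reads
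\begin{equation}\label{eq:one_side}
\langle x,\nu_i\rangle\ge0\qquad\text{for every }x\in C_i.
\end{equation}

Next, we record the one-dimensional estimates to be used on each cell.

\begin{lemma}\label{lem:line}
Let $C$ be a convex set with $\mu(C)>0$, and let $T$ be a non-constant affine function which is non-negative $\mu$-almost everywhere on $C$. Put $H(t)=\mu(C\cap\{T\le t\})/\mu(C)$, and assume that $0<H(1)<1$.
\begin{enumerate}
\item[\rm(i)] If $\mu$ is $s$-concave and $H(1)=F_s(r)$, then $H(t)\le F_s(tr)$ for $0\le t\le1$, and $H(t)\ge F_s(tr)$ for $t\ge1$.
\item[\rm(ii)] If $\mu=\gamma_n$, $H(1)=\Psi(r)$, and $T(x)=\langle x,\nu\rangle/h$ with $|\nu|=1$ and $h\ge r$, then $H(t)\le\Psi(tr)$ for $0\le t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The level sets of $T$ are null, so $H$ is continuous and $H(0)=0$.

(i) Inequality \eqref{eq:s_concave} extends to closed sets by exhaustion. Applied to the sets $C\cap\{T\ge t\}$, it shows that
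\[
F_s^{-1}(H(t))=\frac{1-(1-H(t))^s}{s}\qquad\big(\text{or }-\log(1-H(t))\text{ if }s=0\big)
\]
is convex on the interval $\{t\ge0:H(t)<1\}$. This function equals $0$ at $t=0$ and $r$ at $t=1$. It is therefore at most $tr$ for $t\le1$ and at least $tr$ for $t\ge1$. Where $H(t)=1$ there is nothing to prove.

(ii) By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Prekopa}, the law of $\langle x,\nu\rangle$ under $\gamma_n$ conditioned on $C$ has density $e^{-y^2/2}g_0(y)$ with $g_0$ log-concave. The law of $rT$ then has density proportional to $e^{-h^2y^2/(2r^2)}g_0(hy/r)$. Since $h\ge r$, we can write this density as $g\Psi'$ on $[0,\infty)$, with $g$ log-concave. The function
\[
W(y)=H(y/r)-\Psi(y)=\int_0^y(g-1)\Psi'
\]
vanishes at $0$, at $r$ and at infinity. Suppose that $W(y_0)>0$ for some $y_0\in(0,r)$. Then there are $0<y_1<y_0<y_2<r$ with $g(y_1)>1>g(y_2)$. Log-concavity forces $g<1$ on $[y_2,\infty)$. Hence $W$ is strictly decreasing on $[r,\infty)$, a contradiction.
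\end{proof}

We can now turn to the statements in the introduction.

\paragraph{Proof of Theorems \ref{thm:main} and \ref{thm:centre}.}
Assume first that $K=P$ is a polytope, and use the notation of \eqref{eq:cells}, with $a=F_s(r)$. Let $z$ minimize $G$ on the compact set $P\cap\Omega=\{G\le0\}\cap\Omega$. Then $G\ge G(z)$ on all of $\Omega$. If $\mu$ is even and $P=-P$, we take $z=0$, for which the same inequality holds because $G$ is even and convex.

Since $\mu(\{G<0\})=a>0$, we have $G(z)<0$. Multiplying $\rho$ by a positive constant does not change the cells, so we may assume that $G(z)=-1$. Then $\ell_i(z)\le-\rho_i$, which is the comparison with the support function:
\begin{equation}\label{eq:comparison}
\rho_i\le h_{P-z}(\nu_i),\qquad i=1,\dots,N.
\end{equation}

The function $Y=1+G$ is non-negative on $\Omega$, and on $C_i$ it coincides with the affine function $T_i=1+\ell_i/\rho_i$. By \eqref{eq:cells}, we have $\mu(C_i\cap\{T_i\le1\})=F_s(r)\,m_i$ with the same $r$ for every $i$. We apply Lemma \ref{lem:line}(i) on each cell with $m_i>0$ and add the results. This yields
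\begin{equation}\label{eq:Y}
\mu(\{Y\le t\})\ge F_s(tr)\quad\text{for }t\ge1,\qquad\mu(\{Y\le t\})\le F_s(tr)\quad\text{for }0<t\le1.
\end{equation}
It remains to compare these sets with $P_t=z+t(P-z)$. We have
\[
\{Y\le t\}=\bigcap_{i=1}^N\{\ell_i\le(t-1)\rho_i\},
\]
while $P_t$ is defined by the inequalities $\ell\le(t-1)h_{P-z}(\nu)$, one for each facet of $P$. For $t\le1$, \eqref{eq:comparison} gives $P_t\subset\{Y\le t\}$. For $t\ge1$, the inequalities of the discarded facets hold on $\Omega$, since there $\ell\le0\le(t-1)h_{P-z}(\nu)$. Thus \eqref{eq:comparison} gives $\{Y\le t\}\cap\Omega\subset P_t$. Together with \eqref{eq:Y}, this proves both theorems for polytopes.

Let now $K$ be compact and convex, with $0<\mu(K)<1$. Choose polytopes $P^k$ of measure less than $1$ decreasing to $K$, origin-symmetric if $K$ is. Then $\mu(P^k)=F_s(r_k)$ with $r_k\to r$. Along a subsequence, the corresponding points $z_k\in P^k$ converge to some $z\in K$, and $z=0$ in the symmetric case. For each $t>0$, the indicator functions of $z_k+t(P^k-z_k)$ converge to that of $K_t$ outside the null set $\partial K_t$. Both inequalities therefore pass to the limit. Finally, if $K$ is origin-symmetric and unbounded, we apply the result to $K\cap\{|x|\le R\}$ and let $R\to\infty$. \qed

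\paragraph{Proof of Corollary \ref{cor:moments}.}
We use the classical single-crossing argument, as in \cite{LO}. The distribution function $H(v)=\mathbb P(\|X\|\le v)$ is continuous and $H(0)=0$. Apply Theorem \ref{thm:main} to a ball of the seminorm having measure $1/2$. It gives $b>0$ such that $H(v)\le F_s(bv)\le bv$ for small $v$, and $1-H(v)\le1-F_s(bv)$ for large $v$. Hence the moments in the statement are positive and finite, and the integrals below converge absolutely.

Choose $c>0$ with $M_q(c\,\xi_s)=M_q(\|X\|)$, and set $\Delta(v)=H(v)-F_s(v/c)$. Suppose that $\Delta(v)\ge0$ for some $v>0$. Then either $H(v)=1$, or $H(v)=F_s(r)\in(0,1)$ with $r\ge v/c$. In both cases $\Delta(tv)\ge0$ for all $t\ge1$, by Theorem \ref{thm:main}. So there is $v_0\in[0,\infty]$ such that $\Delta\le0$ on $(0,v_0)$ and $\Delta\ge0$ on $(v_0,\infty)$.

Let $\psi_p(v)=(v^p-1)/p$ and $\psi_0=\log$. These functions are increasing, and Fubini's theorem gives
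\[
\E\psi_p(c\,\xi_s)-\E\psi_p(\|X\|)=\int_0^\infty v^{p-1}\Delta(v)\di v.
\]
By the choice of $c$, the same expression with $q$ in place of $p$ vanishes. If $v_0\in\{0,\infty\}$, this forces $\Delta=0$. Otherwise,
\[
\int_0^\infty v^{p-1}\Delta(v)\di v=\int_0^\infty\big(v^{p-q}-v_0^{p-q}\big)v^{q-1}\Delta(v)\di v\ge0.
\]
In either case $M_p(\|X\|)\le c\,M_p(\xi_s)$, which is the claim. For $s=0$ we have $\E\xi_0^p=\Gamma(p+1)$. \qed

\paragraph{Proof of Theorem \ref{thm:sum}.}
Intersecting with large Euclidean balls, we may assume that $A$ and $B$ are compact. The set $L=\lambda A+\kappa B$ contains both of them, so the claim is clear if $\mu(L)\in\{0,1\}$. Otherwise, let $P\supset L$ be an origin-symmetric polytope with $\mu(P)=F(r)<1$, and consider its cells $C_i$. Put
\[
\alpha_i=\frac{h_A(\nu_i)}{h_P(\nu_i)},\qquad\beta_i=\frac{h_B(\nu_i)}{h_P(\nu_i)}.
\]
These numbers are non-negative and satisfy $\lambda\alpha_i+\kappa\beta_i\le1$. Since $\lambda,\kappa\ge1$, they belong to $[0,1]$.

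Fix $i$ with $m_i>0$, and let $T(x)=\langle x,\nu_i\rangle/h_P(\nu_i)$. By \eqref{eq:one_side}, $T\ge0$ on $C_i$, and by \eqref{eq:cells}, $\mu(C_i\cap\{T\le1\})=F(r)\,m_i$. In the Gaussian case we also have $h_P(\nu_i)\ge r$, because $P$ lies in the strip $\{|T|\le1\}$, whose measure is $\Psi(h_P(\nu_i))$. Thus Lemma \ref{lem:line} applies in both cases. As $A\subset\{T\le\alpha_i\}$, it gives $\mu(A\cap C_i)\le m_iF(\alpha_ir)$. Summing over $i$ and using the concavity of $F$, we get
\[
F(\alpha)=\mu(A)\le\sum_im_iF(\alpha_ir)\le F\Big(r\sum_im_i\alpha_i\Big).
\]
Hence $\alpha\le r\sum_im_i\alpha_i$, and in the same way $\beta\le r\sum_im_i\beta_i$. It follows that
\[
\lambda\alpha+\kappa\beta\le r\sum_im_i(\lambda\alpha_i+\kappa\beta_i)\le r,
\]
so $\mu(P)\ge F(\lambda\alpha+\kappa\beta)$. Letting $P$ decrease to $L$ completes the proof. \qed

\footnotesize
\begin{thebibliography}{99}

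\bibitem{AU1} S.~Armeniakos and J.~Ulivelli, \emph{A new infinitesimal form of the Pr\'ekopa--Leindler inequality with multiplicative structure and applications}, arXiv:2602.10812 (2026).

\bibitem{AU2} S.~Armeniakos and J.~Ulivelli, \emph{A strengthening of the dimensional Brunn--Minkowski conjecture implies the (B)-conjecture}, arXiv:2602.23350 (2026).

\bibitem{Aurenhammer} F.~Aurenhammer, \emph{Weighted skeletons and fixed-share decomposition}, Comput. Geom., 40 (2008), pp.~93--101.

\bibitem{BN} S.~G. Bobkov and F.~L. Nazarov, \emph{Sharp dilation-type inequalities with a fixed parameter of convexity}, J. Math. Sci. (N.Y.), 152 (2008), pp.~826--839.

\bibitem{Borell74} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat., 12 (1974), pp.~239--252.

\bibitem{Borell75} C.~Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar., 6 (1975), pp.~111--136.

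\bibitem{Borell08} C.~Borell, \emph{Inequalities of the Brunn--Minkowski type for Gaussian measures}, Probab. Theory Related Fields, 140 (2008), pp.~195--205.

\bibitem{Fradelizi} M.~Fradelizi, \emph{Concentration inequalities for $s$-concave measures of dilations of Borel sets and applications}, Electron. J. Probab., 14 (2009), pp.~2068--2090.

\bibitem{GM} M.~Gromov and V.~D. Milman, \emph{Generalization of the spherical isoperimetric inequality to uniformly convex Banach spaces}, Compositio Math., 62 (1987), pp.~263--282.

\bibitem{Guedon} O.~Gu\'edon, \emph{Kahane--Khinchine type inequalities for negative exponent}, Mathematika, 46 (1999), pp.~165--173.

\bibitem{Klartag} B.~Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc., 249 (2017).

\bibitem{KS} S.~Kwapie\'n and J.~Sawa, \emph{On some conjecture concerning Gaussian measures of dilatations of convex symmetric sets}, Studia Math., 105 (1993), pp.~173--187.

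\bibitem{Latala} R.~Lata{\l}a, \emph{On the equivalence between geometric and arithmetic means for log-concave measures}, in Convex Geometric Analysis, Math. Sci. Res. Inst. Publ. 34, Cambridge Univ. Press, 1999, pp.~123--127.

\bibitem{LO} R.~Lata{\l}a and K.~Oleszkiewicz, \emph{Gaussian measures of dilatations of convex symmetric sets}, Ann. Probab., 27 (1999), pp.~1922--1938.

\bibitem{LS} L.~Lov\'asz and M.~Simonovits, \emph{Random walks in a convex body and an improved volume algorithm}, Random Structures Algorithms, 4 (1993), pp.~359--412.

\bibitem{MP} V.~D. Milman and A.~Pajor, \emph{Isotropic position and inertia ellipsoids and zonoids of the unit ball of a normed $n$-dimensional space}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1376, Springer, 1989, pp.~64--104.

\bibitem{NT1} P.~Nayar and T.~Tkocz, \emph{The unconditional case of the complex S-inequality}, Israel J. Math., 197 (2013), pp.~99--106.

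\bibitem{NT2} P.~Nayar and T.~Tkocz, \emph{S-inequality for certain product measures}, Math. Nachr., 287 (2014), pp.~398--404.

\bibitem{NSV} F.~Nazarov, M.~Sodin, and A.~Volberg, \emph{The geometric Kannan--Lov\'asz--Simonovits lemma, dimension-free estimates for the distribution of the values of polynomials, and the distribution of the zeros of random analytic functions}, St. Petersburg Math. J., 14 (2003), pp.~351--366.

\bibitem{OpenAI} OpenAI, \emph{The logarithmic Brunn--Minkowski conjecture}, preprint, github.com/openai/math (2026).

\bibitem{PP} G.~Paouris and R.~Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522 (2026).

\bibitem{Prekopa} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged), 34 (1973), pp.~335--343.

\bibitem{Tsuji} H.~Tsuji, \emph{Analytic aspects of the dilation inequality for symmetric convex sets in Euclidean spaces}, Electron. J. Probab., 29 (2024).

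\end{thebibliography}
\end{document}
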